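\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator\dist{dist}
\DeclareMathOperator\OGW{OGW}
\DeclareMathOperator\can{can}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\bx}{\mathbf x}
\newcommand{\bA}{\mathbf A}
\newcommand{\dbar}{\overline\partial}

\title[Convergence of Fukaya algebras]{Convergence of Fukaya algebras and open Gromov--Witten potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The operations of the Fukaya $A_\infty$-algebra of a Lagrangian, and the open Gromov--Witten potential built from them, are formal series in a Novikov variable. We prove that they can be made to converge. For any closed relatively spin Lagrangian in any closed symplectic manifold, we construct a coherent, cyclically symmetric perturbation of the Cauchy--Riemann equation for which the contribution of the disks of area at most $A$ grows at most exponentially in $A$. The resulting algebra is independent of choices up to pseudo-isotopy, and its canonical model is defined over $\R$ for all small values of the Novikov variable. We deduce that the critical values of the potential of a rational Maslov zero Lagrangian in a Calabi--Yau threefold are convergent Puiseux series, and that the open Gromov--Witten invariants of nullhomologous odd-dimensional rational homology spheres grow at most exponentially in area. Under the regularity hypotheses of Solomon and Tukachinsky, our construction recovers theirs.
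\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Fukaya $A_\infty$-algebra of a Lagrangian $L$ in a closed symplectic manifold $(M,\omega)$ counts pseudoholomorphic disks of class $\beta$ with weight $T^{\omega(\beta)}$. Gromov compactness makes these counts into formal series, but it says nothing about the size of their coefficients. It has been expected since Kontsevich's formulation of homological mirror symmetry~\cite{Kon95} that the series converge when $T$ is small. The expectation is especially concrete for the open Gromov--Witten potential
\begin{equation}\label{potential}
\Psi(b)=\m_{-1}+\sum_{k\geq0}\frac1{k+1}\langle\m_k(b^{\otimes k}),b\rangle
\end{equation}
of a Lagrangian in a Calabi--Yau threefold. Its values on bounding cochains should be relative periods of the mirror family~\cite{MW09,W12}, and hence analytic functions.

The potential was constructed by Fukaya~\cite{F10,F11} for Calabi--Yau threefolds, by Solomon and Tukachinsky~\cite{ST21,ST22} in all dimensions under regularity hypotheses, and by Hirschi and Hugtenburg~\cite{HH26} in general. Haney~\cite{Han24} asked over which coefficients it is defined, and constructed it under regularity hypotheses over any field of characteristic zero. In all of these works $T$ is a formal variable. The convergence theorems of~\cite{F10}, and those that follow from the reverse isoperimetric inequality~\cite{GS14}, are non-archimedean in $T$. Convergence for real $T$ is known in examples where the disks can be counted, such as the real quintic~\cite{PSW08} and semi-Fano toric fibers~\cite{CLLT17}. Published convergence theorems for closed curves also rely on extra structure, such as semisimplicity or a torus action~\cite{CI15,Iri26}. For a general projective variety McLean has obtained a factorial bound, as discussed in~\cite{Iri26}.

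There are two obstacles to a general estimate. Virtual techniques perturb the moduli spaces below a given area by an amount which is only known to be small enough for that area, and so they give no control as the area grows. Moreover, the individual operations $\m_{k,\beta}$ are not invariants. They cannot be estimated one at a time, each with a convenient perturbation. A single coherent perturbation has to work in all classes at once.

The purpose of this paper is to construct such a perturbation. Let $\mathcal A(L)$ and $\mathcal A(M)$ be the complexes of flat forms in the sense of Whitney~\cite{Whi57}, that is, bounded forms with bounded differential. They compute real cohomology. Norms of operations refer to the $L^\infty$ norm.

\begin{theorem}\label{main}
Let $L$ be a closed connected relatively spin Lagrangian in a closed symplectic manifold $(M^{2n},\omega)$, and let $J$ be $\omega$-tame. There is $\hbar>0$ such that, for every $0<\kappa\leq\hbar/10$, the perturbation of Section~\ref{perturbation} can be chosen so that it defines operations
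\[
\q^\beta_{k,\ell}\colon\mathcal A(L)^{\otimes k}\otimes\mathcal A(M)^{\otimes\ell}\to\mathcal A(L),\qquad \q^\beta_{-1,\ell}\colon\mathcal A(M)^{\otimes\ell}\to\R
\]
which are cyclically symmetric and satisfy the $A_\infty$ structure equations of~\cite{ST22}. Leaving aside $\q^0_{1,0}=d$, they have the following properties.
\begin{itemize}
\item[(i)] If $\beta\neq0$ and $\q^\beta_{k,\ell}\neq0$, then $\omega(\beta)\geq\hbar-\kappa(k+\ell+1)$.
\item[(ii)] There is a constant $C$ such that, for all $A\geq0$, $k\geq-1$ and $\ell\geq0$,
\[
\sum_{\omega(\beta)\leq A}\|\q^\beta_{k,\ell}\|\leq\ell!\,C^{A+k+\ell+2}.
\]
\end{itemize}
Up to pseudo-isotopy, the operations are independent of $J$ and of the perturbation. Under the regularity hypotheses of~\cite{ST21,ST22}, they are pseudo-isotopic to the operations defined there.
\end{theorem}

The estimate survives homological perturbation.

\begin{theorem}\label{convergence}
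There is $T_0>0$ such that the canonical model of this structure on $H^*(L;\R)$ satisfies
\[
\sum_\beta\|\q^{\can,\beta}_{k,\ell}\|\,T^{\omega(\beta)}\leq\ell!\,T^{-3\kappa(k+\ell)}
\]
for all $k,\ell\geq0$ and all real $0<T\leq T_0$. For each such $T$ it is therefore a curved cyclic $A_\infty$-algebra over $\R$. Its bulk-deformed Maurer--Cartan equation and its potential converge absolutely on inputs of norm less than $T^{3\kappa}$.
\end{theorem}

A bounding cochain may be a divergent series even when the algebra converges. In the Calabi--Yau case its potential converges nonetheless.

\begin{corollary}\label{cy}
Suppose that $n=3$, that the Maslov class of $L$ vanishes, and that $\omega$ takes rational values on $H_2(M,L;\mathbb Z)$. Take $\kappa$ rational. For every $GL(1,\C)$ local system on $L$ and every bounding cochain $b$ of valuation greater than $3\kappa$, the series $\Psi(b)$ is a Puiseux series in $T$ with positive radius of convergence.
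\end{corollary}

Here $\kappa$ can be as small as we like. As in~\cite{F11,Han24}, the series $\Psi(b)$ is an invariant up to a count of spheres meeting $L$, which does not depend on $b$ or on the local system. A chain bounding $L$ removes this ambiguity, and for homology spheres it leads to numerical invariants, which we define in Section~\ref{spheres}.

\begin{corollary}\label{growth}
Let $L$ be an odd-dimensional rational homology sphere which bounds a real chain in $M$, and let $\gamma_1,\ldots,\gamma_m$ be closed forms of positive even degree vanishing on $L$. There is a constant $C$ such that the open Gromov--Witten invariants with $k$ boundary point constraints satisfy
\[
|\OGW_{\beta,k}(\gamma_{j_1},\ldots,\gamma_{j_\ell})|\leq k!\,\ell!\,C^{|\omega(\beta)|+k+\ell+1}.
\]
\end{corollary}

The proof of Theorem~\ref{main} runs as follows. Away from its long necks, a curve of area $A$ with $p$ marked points is covered by $N=O(A+p)$ charts on which it has bounded derivatives. We attach independent random variables to geometric features of the curve, namely its necks and its transverse intersections with finitely many fixed submanifolds. Each triple of features determines a coordinate on the domain, and in this coordinate we add a random inhomogeneous term to the equation. Its amplitude does not depend on $A$, and the construction is automatically compatible with bubbling. We show that the linearized equation then has a right inverse which is bounded independently of $N$. Consequently the space of solutions is covered by $C^N$ uniformly Lipschitz graphs of dimension $O(N)$, and each graph contributes at most $C^N$.

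Several ingredients are borrowed. Integration over a continuous family of perturbations comes from~\cite{F10,FOOO20}, and the use of intersection points to rigidify the domain from~\cite{FO99,CM07}. Thick--thin decompositions with explicit dependence on the area were studied by Groman and Solomon~\cite{Gro13,GS14,GS16}. Our treatment of necks combines the gluing equations of~\cite{DK90} with the anti-gluing of~\cite{HWZ17}. Bounding an average number of solutions by a volume is a classical device, used for instance by Arnold~\cite{Arn90} in dynamics.

Our model has two limitations. First, the perturbation is not compatible with forgetting marked points. There is thus no strict unit, and classes of negative area can occur when there are many inputs, to the extent allowed by~(i). Section~\ref{theogw} explains why the potential can still be defined. Second, we compare the model with an earlier one only in the regular case. In general it is a new regularization of the usual moduli spaces, and we do not carry out the comparison with the Kuranishi constructions of~\cite{F10,HH26}.

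The order in which the auxiliary constants are chosen matters, and it is recorded in Appendix~\ref{choices}.

\section{A coherent perturbation}\label{perturbation}
Fix a Riemannian metric on $M$ for which $L$ is totally geodesic. The construction depends on further data, chosen in the order
\[
\theta,\quad\mathcal P,\quad\theta_1,\quad K,\quad m,\quad (W_j),\quad\eta,\quad r_0,\quad\varepsilon .
\]
The number $K$ is large and the other numbers are small. No constant below depends on the curve. Until Section~\ref{bound}, the constants $C$ and $c$ may depend on all of the data except $\varepsilon$. We write $C_*$ and $c_*$ for \emph{basic} constants, which depend on nothing chosen after $\theta_1$.

\subsection{Frames}
Let $S=\C\cup\{\infty\}$ and $G=PSL_2(\C)$. We call $h\in G$ a \emph{frame}. It transports the unit round metric to a metric $d_h$ on $S$, with balls $B_h(z,r)$. We write $(k:h)$ for the ratio of the length elements of $d_k$ and $d_h$, and $\dist(h,k)$ for the distance in the hyperbolic space $G/SO(3)$. The \emph{zoom} of $h$ at $(z,r)$ is a frame in which $B_h(z,r)$ is a hemisphere centered at $z$.

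A \emph{piece} consists of a domain $\Sigma$, which is either $S$ or the closed upper half of $S$, a finite set $P\subset\Sigma$ of \emph{special points}, and a continuous map $u\colon(\Sigma,\partial\Sigma)\to(M,L)$ of finite energy which is $C^1$ away from $P$. If $\Sigma$ is a disk, we extend $u$ and $P$ to $S$ by reflection. We declare that $|du|=\infty$ on $P$. For $\vartheta>0$ put
\[
\rho^\vartheta_h(z)=\min\Bigl(1,\ \inf_{\zeta\in S}\bigl(d_h(z,\zeta)+\vartheta/|du|_h(\zeta)\bigr)\Bigr),\qquad\rho_h=\rho_h^\theta .
\]
This function is $1$-Lipschitz. If $\rho^\vartheta_h(z)\geq r$, then $|du|_h\leq2\vartheta/r$ on $B_h(z,r/2)$. If $\rho^\vartheta_h(z)\leq r<1$, then $|du|_h\geq\vartheta/r$ somewhere within distance $r$ of $z$.

We say that $h$ is \emph{$\delta$-spread} if $|du|_h\geq\delta$ at two points whose $d_h$-distance is at least $\delta$.

\begin{lemma}\label{frames}
Let $h$ be $\delta$-spread. The following hold with $C$ depending only on $\delta$.
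\begin{itemize}
\item[(a)] For every frame $k$, we have $\rho_k\leq C\,(k:h)$.
\item[(b)] If $k$ is also $\delta$-spread and $\rho_h(z),\rho_k(z)\geq\delta$ for some $z$, then $\dist(h,k)\leq C$.
\end{itemize}
\end{lemma}
\begin{proof}
We claim that $\dist(h,k)$ is bounded whenever $\rho_k(z)\geq\delta$ and $(h:k)(z)\geq1$. Use the upper half-space model with $z=0$, $k=(0,1)$ and $h=(w,t)$. Then $t/(t^2+|w|^2)\geq1$, so $t\leq1$ and $|w|^2\leq t$. One of the two points that make $h$ spread lies within $Ct$ of $w$, and there $|du|_k\geq c/t$. For small $t$ this contradicts $\rho_k(z)\geq\delta$, which proves the claim. Part~(b) follows by symmetry. Part~(a) follows by applying the claim to the zoom of $k$ at $(z,\rho_k(z)/2)$.
\end{proof}

\subsection{Spots and labels}
We use the soft inequality
\[
[a\leq b]=\max(0,\min(1,2-a/b)),
\]
which equals $1$ if $a\leq b$ and $0$ if $a\geq2b$. Define
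\[
\Theta(h)=\prod_{e\in\{0,1,\infty\}}[\rho_h^{\theta_1}(h(e))\leq1/10].
\]
If $\Theta(h)>0$, then $|du|_h\geq5\theta_1$ at three points whose mutual distances exceed $1$.

Let $\mathcal P$ be a finite set of smooth maps $\pi\colon M\to\R^2$. For $z\in S$ and $0<r\leq1$ define
\begin{align*}
\chi_\pi(h,z,r)={}&[4r\leq\min(\rho_h(z),d_h(z,\partial\Sigma))]\cdot[\theta_1\leq r\sigma]\\
&\cdot[r\,o\leq\theta_1/20]\cdot[|\pi u(z)|\leq\eta\theta_1],\\
\chi_0(h,z,r)={}&[r\leq\eta/2]\cdot[\rho_h^{\theta_1}(z)\leq\eta^2r]\cdot\inf_{\eta r\leq d_h(\zeta,z)\leq r/\eta}[d_h(\zeta,z)/2\leq\rho_h^\eta(\zeta)].
\end{align*}
Here $\sigma$ is the least singular value of $d(\pi u)$ at $z$, and $o$ is the oscillation of $d(\pi u)$ on $B_h(z,r)$, both in normal coordinates for $d_h$. A \emph{spot} is a triple $(h,z,r)$ with $\Theta(h)>0$, together with a choice of one of these weights which is positive on it.

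If $\chi_\pi>0$ we speak of a \emph{sheet spot}. Then $\pi u$ has exactly one zero $y$ in $B_h(z,r)$, and $d_h(y,z)\leq5\eta r$. The \emph{label} of the spot is $(\pi,y)$.

If $\chi_0>0$ we speak of a \emph{neck spot}. Then $|du|_h\leq4\eta/d_h(\cdot,z)$ on the annulus $\eta r\leq d_h(\cdot,z)\leq r/\eta$, while $|du|_h\geq\theta_1/(2\eta^2r)$ at a point enclosed by this annulus. Relate two neck spots if the symmetric difference of their disks $B_h(z,r)$ has no special point and has energy less than $\theta_1^2$. The \emph{label} of a neck spot is its class in the equivalence relation that this generates.

For a label $A$, put
\[
\mu_A(h,z)=\sum_{\bullet\in\mathcal P\cup\{0\}}\int_0^1\chi_\bullet(h,z,r)\,\mathbf 1_{\{\text{label}=A\}}\;r\,dr.
\]
Then $\sum_A\mu_A\leq\#\mathcal P+1$.

\subsection{The perturbed equation}
Fix vector fields $V_1,\ldots,V_d$ spanning $TM$, and cover the standard sphere by finitely many balls $B(z_j,m/2)$. Let $W_j$ be an oriented space, of finite even dimension, of smooth $\R^d$-valued $1$-forms supported in $B(z_j,m)$. Let $\varpi_j$ be a nonnegative top-degree form on $W_j$ of integral $1$, supported in the unit ball. For $w\in W_j$ set
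\[
\lambda_h(w)=\Bigl(\sum_lV_l(u)\otimes h_*w^l\Bigr)^{0,1}.
\]
An \emph{index} is a pair $i=(\bA,j)$, where $\bA=(A_0,A_1,A_\infty)$ is a triple of labels. To each index we attach a variable $w_i\in W_j$ with $|w_i|<2$. Using Haar measure on $G$, define
\begin{align}
\mu_i(h)&=\Theta(h)\,[4m\leq\rho_h(hz_j)]\prod_e\mu_{A_e}(h,h(e)),\nonumber\\
\nu(u,w)&=\varepsilon\sum_i\int_G\mu_i(h)\,\lambda_h(w_i)\,dh.\label{nu}
\end{align}
This formula is natural under isomorphisms of pieces, and it does not involve any numbering of the special points.

\begin{definition}
A \emph{solution} is a stable genus zero nodal map to $(M,L)$ with marked points and at most one boundary component, together with variables $w$ for each irreducible component, such that
\[
\dbar_Ju=\nu(u,w)
\]
on each component. Here a component is regarded as a piece whose special points are its marked points and nodes. When there are no boundary marked points, we also allow a constant disk whose only special point is an interior node. This is the usual collapsed boundary.
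\end{definition}

\begin{lemma}\label{small}
For any piece, if $\rho_k(z)\geq\delta$, then on $B_k(z,\delta/4)$ the form $\nu(u,w)$ is a smooth function of $(\zeta,u(\zeta))$. Its derivatives of any given order in the frame $k$ are at most $C(\delta)\,\varepsilon$.
\end{lemma}
\begin{proof}
A frame $h$ contributing at $\zeta$ is spread and has $\rho_h(\zeta)\geq m$. By Lemma~\ref{frames}(b), such frames form a set of bounded diameter, and hence of bounded measure. By Lemma~\ref{frames}(a), each has $(h:k)\leq C$ on $B_k(z,\delta/2)$, and Cauchy's estimates bound the higher derivatives of the coordinate change. Finally, $\sum_i\mu_i\leq C$.
\end{proof}

\section{Thick and thin parts}\label{thickthin}
In this section $(\Sigma,P,u)$ is a stable piece of a solution. We find a finite set $Y\subset S$ which governs its geometry, and we use $Y$ to decompose the domain.

\subsection{Peaks}
For a round disk $B\subset S$, let $f_B$ be the norm of $du$ in the Poincar\'e metric of $B$. If $f_B\leq\theta$, then Lemma~\ref{small} and elliptic regularity bound the derivatives of $u$ by multiples of $\theta$ on compact subsets of $B$, up to $\partial\Sigma$. This uses that $\partial\Sigma$ has bounded curvature there. Otherwise $\Sigma$ or its mirror image would be a tiny disk in $B$. Then $P=\emptyset$ and $du$ would be tiny in some round metric, so that $\Theta=0$ and $u$ would be constant.

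Call $B$ a \emph{peak disk} if $f_B$ attains a maximum equal to $\theta$. Its \emph{core} is a hyperbolic ball of small fixed radius about a maximum point. A disk without special points on which $\sup f_B>\theta$ contains a peak disk, as one sees by shrinking it. If the cores of two peak disks meet, then evaluating $du$ at their centers shows that their Poincar\'e metrics agree there within a factor of $2$. Each core then lies in the other disk.

Choose a maximal family of peak disks with centers in $\Sigma$ and disjoint cores. Since $\dbar_Ju=O(\varepsilon)$, the singular values of $du$ on a core are comparable to $\theta$. Embed $M$ in a Euclidean space, and let $\mathcal P$ consist of the projections to coordinate planes followed by translations from a fine finite grid. Each core then contains three disjoint disks of a definite size in the interior of $\Sigma$, each centered at a zero of some $\pi u$ where the singular values of $d(\pi u)$ are comparable to $\theta$. We take $\theta_1$ so small that each of these disks has energy at least $4\theta_1^2$.

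Let $Y$ consist of $P$, these centers, and their mirror images. A \emph{triple frame} is a frame sending $0,1,\infty$ into $Y$, and $\mathcal T$ denotes the set of triple frames. We have the following properties.
\begin{itemize}
\item[(Y1)] $\#Y\leq\#P+C_*E(u)$, where $E$ is the energy.
\item[(Y2)] If a round disk $B$ contains no special point and at most one point of $Y$, then $f_B\leq\theta$.
\item[(Y3)] Let $\dist(h,\mathcal T)\leq1$, let $y\in Y\setminus P$, and put $\delta=d_h(y,Y\setminus y)$. Then $|du|_h(y)\geq100\,\theta_1/\delta$. Moreover, there are $\pi$ and $r_y\geq c_*\delta$ such that $\chi_\pi(h,z,r)=1$ whenever $r_y\leq r\leq2r_y$ and $d_h(z,y)\leq c_*\eta r$.
\end{itemize}
Property (Y2) holds because every peak disk contains three points of $Y$. For (Y3), note that $h$ sees three separated points of $Y$. Its metric therefore cannot concentrate in the disks about $y$ and its two companions, and on smaller concentric disks it is comparable to $\delta$ times the Poincar\'e metric. Hence $\sigma$ is comparable to $\theta/\delta$, and the second derivatives of $u$ are $O(\theta/\delta^2)$. Since $\theta_1\ll\theta$, we may take $r_y=2\theta_1/\sigma$.

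\begin{lemma}\label{decay}
Consider a round annulus which is disjoint from $Y$, and is either disjoint from $\partial\Sigma$ or invariant under reflection. In its cylindrical metric, at distance $s\geq1$ from its ends,
\[
|du|\leq C_*\theta e^{-3s/4}+C\varepsilon.
\]
If $\nu$ vanishes on the annulus, then $|du|\leq C_*e^{-3s/4}\sup|du|$.
\end{lemma}
\begin{proof}
By (Y2), $|du|$ is at most a universal multiple of $\theta$ for $s\geq1$. Fix a large universal number $l$ and take $\theta$ small. A segment of length $2l$ maps into a small coordinate ball in which $J$ is standard at the center, and in which $L=\R^n$ if the segment meets $\partial\Sigma$. On the interior of the segment, $u$ differs in $C^1$ from a holomorphic map with the same boundary condition by $O(\theta\sup|du|)+C\varepsilon$. Expanding in Fourier series, we find that $|du|$ in the middle is at most $e^{-3l/4}\sup|du|+C\varepsilon$, with the supremum taken over the segment. Iterating gives both statements.
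\end{proof}

\begin{lemma}\label{triples}
The set $\mathcal T$, and the set of frames with $\Theta>0$, are covered by $\#Y$ balls of radius $C_*$. Moreover $\#Y\geq3$.
\end{lemma}
\begin{proof}
Fix a round metric and nested maximal $2^{-j}$-separated subsets $Y_j\subset Y$. Suppose that the closest pair $y,y'$ of a triple has distance between $2^{-j}$ and $2^{1-j}$. The frame of the triple is then at bounded distance from the zoom at $(y,2^{-j})$. The points of $Y_{j+2}$ nearest to $y$ and $y'$ are distinct, and they cannot both lie in $Y_{j-2}$. So every triple frame is at bounded distance from the zoom at $(y'',2^{-i})$, where $y''\in Y$ and $i$ is the first level at which $y''$ appears. This proves the claim about $\mathcal T$.

If $h$ is far from $\mathcal T$, or if $\mathcal T$ is empty, then $Y$ lies in two tiny $d_h$-balls. If also $\Theta(h)>0$, one of the three points where $|du|_h\geq5\theta_1$ is away from both balls. It lies deep in an annulus as in Lemma~\ref{decay}, which is a contradiction.

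Finally, if $\#Y\leq2$ then $\nu=0$, and Lemma~\ref{decay} shows that $u$ is constant. This contradicts stability.
\end{proof}

Let $N$ be the sum of the numbers $\#Y$ over all pieces of a solution.

\begin{lemma}\label{energy}
Given $\kappa>0$, if $\varepsilon$ is small, then every solution of class $\beta$ and energy $E$ with $p$ marked points satisfies
\[
N\leq C_*(E+p),\qquad\omega(\beta)\geq c_JE-\kappa p.
\]
Here $c_J>0$ depends only on $\omega$, $J$ and the metric.
\end{lemma}
\begin{proof}
A stable piece whose domain is unstable contains a peak disk. So the number of nodes is at most $C_*(E+p)$, and the first bound follows from (Y1). The $L^2$ norm of a $1$-form is conformally invariant, and the frames contributing to $\nu$ at any one point have bounded measure. Lemma~\ref{triples} and the Cauchy--Schwarz inequality therefore give $\int|\nu|^2\leq C\varepsilon^2N$. Tameness gives $2c_JE\leq\omega(\beta)+C\int|\nu|^2$, and the second bound follows.
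\end{proof}

\subsection{Necks and charts}
A \emph{gap} is a partition of $Y$ into two nonempty parts, neither of which is a single non-special point, that are separated by a round annulus of cylindrical length at least $3K$. For each gap choose such an annulus which can be lengthened only by a bounded amount, and make these choices compatibly with reflection. If one part is a special point, the annulus is a punctured disk. Removing a collar of length $K$ from each finite end leaves a \emph{neck}.

Distinct necks are disjoint. Indeed, distinct gaps are nested, and we may put a point of the innermost part at $0$, a point between the two gaps at $1$, and a point of the outermost part at $\infty$. One neck then lies in $|z|\leq C_*e^{-K}$ and the other in $|z|\geq c_*e^K$. In particular, a neck is either invariant under reflection or disjoint from $\partial\Sigma$. The two punctured disks at a node are regarded as a single neck of infinite length.

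Cut the curve along its necks and fill in the holes. This produces a tree of spheres and disks $\Sigma_v$, which we call \emph{components} from now on. Each hole is a disk or half-disk $\{|x|\leq1\}$ in a M\"obius coordinate $x$. A \emph{direction} of $\Sigma_v$ is a hole or a point of $Y$ on it, including mirror images if $\Sigma_v$ is a disk. Each component has at least three directions, by the definition of a gap. A triple frame \emph{belongs} to $\Sigma_v$ if its three points lie in different directions.

One case needs separate mention. If reflection exchanges the two parts of a gap, then $\partial\Sigma$ is the middle circle of its neck. We then regard a collar of $\partial\Sigma$ of fixed width, with its hole filled in, as an extra component called the \emph{ghost disk}. A collapsed boundary is also a ghost disk. When discussing $\nu$, we count the ghost disk as part of its neck.

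Choose a round metric, invariant under reflection if $\Sigma$ is a disk, in which the diameter of $Y$ is bounded below. Let $d_2(z)$ be the distance from $z$ to the second nearest point of $Y$, with special points counted twice. Cover the complement of the necks by a Whitney family of balls whose radii are a small multiple of $d_2$. We call these balls \emph{Whitney charts}, and we identify a chart with its zoom frame. Together with the disks $\{|x|<5\}$, they form an atlas on each component. The number of neighbors of a chart and the transition maps are bounded by basic constants. By (Y2), so are the derivatives of $u$ in the Whitney charts.

\begin{lemma}\label{atlas}
There is $R=R(K)$ such that every Whitney chart is within distance $R$ of a triple frame belonging to its component. The total number of charts is at most $CN$. At distance $s$ from the ends of a neck, $|du|\leq C_*e^{-3(K+s)/4}$, and $\nu=0$ if $s\geq C$.
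\end{lemma}
\begin{proof}
If a chart were far from all triple frames of its component, then in its frame $Y$ would lie in two tiny balls at a definite distance from each other and from the center of the chart. This center would then lie in a neck. Since boundedly many charts have their frames in any unit ball, the count follows from Lemma~\ref{triples}.

By Lemma~\ref{frames}(b), a frame contributing to $\nu$ at a point of a neck is at bounded distance from the frame of the unit segment through that point. The latter is at distance at least $s$ from $\mathcal T$, so $s\leq C$. Lemma~\ref{decay} now gives the gradient bound, once $\varepsilon$ is small.
\end{proof}

\section{Charts on the moduli spaces}\label{charts}
\subsection{Gluing}
Put $\delta_K=e^{-K/12}$. At a neck with hole coordinates $x$ and $y$, we glue the two components by
\[
(x-a_+)(y-a_-)=t,\qquad|t|<e^{-K/3},
\]
and we place a marked point at $x=a$. On the boundary, the parameters $a$ are real and $t$ lies in a half-line. For a ghost disk we use its automorphisms to arrange that $a_-=0$ and $t\geq0$. We measure changes in $t$ by means of $\tau=t/|t|^{3/4}$. After a diffeomorphism which is a translation on $|x|\leq2$, the parameters $a$ enter only through the complex structure on $2\leq|x|\leq3$.

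Write a neck as a cylinder or strip with coordinates $(s,\varphi)$, where $-l\leq s\leq l$ and $|t|=e^{-2l}$. It maps into a coordinate ball of radius $C_*\delta_K$, in which $J=i$ at the center and, for a strip or the neck of a ghost disk, $L=\R^n$. The equation reads $\dbar u+\mathcal N(u)=0$, where $\dbar=\partial_s+i\partial_\varphi$ and
\[
\mathcal N(u)=(J(u)-i)\partial_\varphi u-2\nu(\partial_s).
\]
Let $\phi_+$ equal $1$ for $s\leq l-1$ and vanish near $s=l$, and put $\phi_-(s)=\phi_+(-s)$. Let $\psi_+$ equal $1$ for $s\leq-1$ and $0$ for $s\geq1$, and put $\psi_-=1-\psi_+$. We write
\[
u=p+\phi_+\xi_++\phi_-\xi_-,
\]
where $p$ is constant and $\xi_+,\xi_-$ are decaying functions on $s\geq-l$ and $s\leq l$. Thus $p+\xi_\pm$ are maps on the two filled holes. We impose the pair of equations
\begin{equation}\label{split}
\dbar\xi_\pm+\phi_\mp'\xi_\mp+\psi_\pm\mathcal N(u)=0.
\end{equation}

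Combining these with coefficients $(\phi_+,\phi_-)$ gives the equation for $u$. Combining them with coefficients $(\psi_-,-\psi_+)$ gives
\[
\dbar\widehat\xi+\psi_+'(u-p)=0,\qquad\widehat\xi=\psi_-\xi_+-\psi_+\xi_-,
\]
on the infinite cylinder or strip. Given $u$, there is exactly one $p$ for which this has a decaying solution, and that solution is unique. Since $\phi_+\psi_++\phi_-\psi_-=1$, solutions $u$ correspond bijectively to solutions of~\eqref{split}. For $t=0$, and at a marked point, the coupling is absent. By Lemma~\ref{atlas}, the functions $\xi_\pm$ of a solution, and their cylindrical derivatives, are $O(\delta_K|x|^{3/4})$ and $O(\delta_K|y|^{3/4})$ respectively.

In this way a solution gives a map $v_0$ on the union of the components. A \emph{model} consists of the components with their atlases, the coordinates on $M$ used for the necks, and such a map $v_0$. We allow the charts and hole coordinates to be moved by elements of $G$ close to the identity.

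Given a model, let $\mathcal E$ be the space of sections $\xi$ of $v_0^*TM$ which are tangent to $L$ on the boundary and match at the nodes. Its norm is the supremum of the $C^{2,1/2}$ norms on the Whitney charts, the values $|p|$, and the cylindrical $C^{2,1/2}$ norms of $|x|^{-1/4}\xi_+$ and $|y|^{-1/4}\xi_-$. Let $\mathcal F$ be the corresponding space of $(0,1)$-forms of class $C^{1,1/2}$. All finite products below also carry the supremum norm. Use an exponential map which is linear in the chosen coordinates near the holes. Then each point of
\[
\mathcal B=\{\bx=(\xi,a,t):\ \|\xi\|<r_0,\ |a|<r_0\}
\]
determines a glued map, and the equation takes the form
\[
F(\bx)=\nu(\bx,w)\in\mathcal F,
\]
with~\eqref{split} used on the holes. Note that $t$ ranges over all of its allowed values.

Let $D\colon\mathcal E\to\mathcal F$ be the linearized Cauchy--Riemann operator at $v_0$, modified by $O(\delta_K)$ so that it equals $\dbar$ on the disks $|x|<5$. We will use two estimates.
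\begin{itemize}
\item[(F1)] $F(\xi,a,t)-D\xi$ is Lipschitz in $\xi$ with constant $C_*(\delta_K+r_0)$.
\item[(F2)] If $\xi$ comes from a solution in $\mathcal B$, then $F(\xi,a,t)$ is $C$-Lipschitz in $(a,\tau)$.
\end{itemize}
Both are clear on the Whitney charts. On a neck, $J(u)-i$ is $O(\delta_K+r_0)$ and the coupling $\phi_\mp'\xi_\mp$ has norm $O(|t|^{1/4})$, which gives (F1). For (F2), a solution decays at rate $3/4$ by Lemma~\ref{decay}. On the support of $\psi_+$ we have $|x|\geq c|t|^{1/2}$. So the derivative of the first equation in~\eqref{split} with respect to $\log t$ has norm at most $C\sup|t/x|^{3/4}|x|^{-1/4}\leq C|t|^{1/4}$.

\subsection{Dependence of the perturbation on the curve}
For every $\bx\in\mathcal B$, the gradient of the glued map on the necks is at most $C_*(\delta_K+r_0)e^{-s/4}$, which is much less than $\theta_1$. The non-special points of $Y$ persist as zeros of the maps $\pi u$, with at least half of their gradient and surrounding energy. Beyond each end of a neck there is such a point or a special point. Thus every Whitney chart is within distance $R+1$ of a frame in which $|du|\geq c_*$ at three separated points. Unit segments of the necks, which we also call charts in this subsection, are $c_*$-spread.

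\begin{lemma}\label{labels}
The label of a sheet spot of $\bx\in\mathcal B$ corresponds to one of at most $C$ nondegenerate zeros of the maps $\pi v_0$ in each Whitney chart. The label of a neck spot corresponds to a side of a neck. This embeds the labels of $\bx$ in a finite set depending only on the model, and the label of a spot is locally constant as the spot and $\bx$ vary.
\end{lemma}
\begin{proof}
Consider a sheet spot with $z$ in a chart $U$. By Lemma~\ref{frames}(a), $r\leq\rho_h(z)\leq C(h:U)(z)$. So the least singular value of $d(\pi u)$ in the chart is at least $\theta_1/C$. On a neck $C$ is basic, and this is impossible. In a Whitney chart, zeros with this property are separated. For small $r_0$, each lies next to a unique zero of $\pi v_0$.

Consider a neck spot, and let $k$ be the zoom of $h$ at $(z,r)$. It is $c_*$-spread, and $\rho_k\geq c_*$ on the circle $\partial B_h(z,r)$. Suppose that this circle meets a Whitney chart. By Lemma~\ref{frames}(b), $k$ is then at a distance depending only on $K$ from a frame with three separated points where $|du|\geq c_*$. One of these points lies in the annulus of the spot, where the cylindrical gradient is $O(\eta)$. This is a contradiction for small $\eta$.

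So the circle lies in a neck. It goes around the neck, since each of its sides contains a point where the Poincar\'e norm of $du$ is at least $c_*$. Two such disks on the same side of the same neck differ by a set of energy less than $\theta_1^2$. Any other two differ by a set which contains a special point or has energy at least $2\theta_1^2$.
\end{proof}

We can therefore index the variables $w$ by one finite set on all of $\mathcal B$. A variable whose labels do not occur at $\bx$ does not enter the equation there.

\begin{lemma}\label{lipschitz}
For fixed $w$, the map $\nu\colon\mathcal B\to\mathcal F$ is $C\varepsilon$-Lipschitz in $(\xi,a,\tau)$. This includes the loci where some $t$ vanishes, on which $\nu$ is computed separately on each piece.
\end{lemma}
\begin{proof}
Fix a chart $U$ on a component $\Sigma_v$, and identify $S$ with $\Sigma_v$ or its double. By Lemma~\ref{frames}(b), the frames contributing on $U$ lie at bounded distance from $U$. By the decay of the gradient, there are none if $U$ is deep in a neck. Fix a frame $h$ in this bounded set, and move along a path of unit speed in $\mathcal B$ on which no $t$ vanishes.

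Every other component is embedded in $S$ by a composition of fixed M\"obius maps and maps $x=a_++t/(y-a_-)$. Each step sends a disk $\{|x|<2\}$ into the half-size disk of the previous step, and so contracts the Poincar\'e metric by a definite factor. Summing a geometric series shows that the embedding of any chart $U'$ moves with bounded speed in $d_h$. By Cauchy's estimate, the function $(h:U')$ on $U'$ also varies with bounded speed.

Next let $\vartheta\in\{\theta,\theta_1,\eta\}$. Suppose that the infimum defining $\rho_h^\vartheta(z)<1$ is attained at a non-special point $\zeta\in U'$. Then
\[
\vartheta\,(h:U')/|du|_{U'}=\rho^\vartheta_h\leq C\,(h:U')\quad\text{at }\zeta,
\]
by Lemma~\ref{frames}(a). So $|du|_{U'}(\zeta)\geq c$. Hence $d_h(z,\zeta)+\vartheta/|du|_h(\zeta)$ varies with bounded speed when $\zeta$ is held fixed in $U'$. The same is true if $\zeta$ is special. It follows that $\rho_h^\vartheta$ varies with bounded speed, as do $\Theta(h)$ and $d_h(\cdot,\partial\Sigma)$.

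On the ball of a sheet spot we have $\rho_h\geq r$, and therefore $(h:U')\geq cr$. The $U'$-coordinate of a fixed point of $S$ thus moves with speed at most $C/r$. The same bound follows for $\pi u$ and for $r\,d(\pi u)$. Altogether, each weight $\chi_\bullet(h,z,r)$ varies with speed at most $C/r$, and this is integrable against $r\,dr$. By Lemma~\ref{labels}, the speeds of the functions $\mu_i(h)$ have bounded sum. This gives the Lipschitz bound.

As a parameter $t$ tends to $0$, everything beyond that neck converges to the node in $d_h$, and $|du|_h\to\infty$ somewhere in this region. So the functions $\rho_h^\vartheta$ and the weights converge to those of the piece on which the node is a special point. If the collapsing region contains $\partial\Sigma$, then $d_h(\cdot,\partial\Sigma)\geq\rho_h$ in the limit, so this term drops out of $\chi_\pi$. The far side of the neck becomes the label of the node. Dominated convergence now shows that $\nu$ is continuous at $t=0$.
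\end{proof}

\subsection{Uniform transversality}
A chart may be far from all spots, and then the perturbation is weak on it. The next lemma shows that the total loss is only exponential.

\begin{lemma}\label{anchors}
Given a solution, one can assign to each Whitney chart $U$ a frame $h_U$ with $\dist(h_U,U)\leq R+1$, a triple of labels $\bA_U$, and an integer $D_U\geq1$, such that $\sum_UD_U\leq CN$ and the following hold for $i=(\bA_U,j)$.
\begin{itemize}
\item[(a)] The function $\mu_i$ is supported within $C_*\eta$ of $h_U$ in $G$.
\item[(b)] If $\rho_{h_U}(h_Uz_j)\geq8m$, then $\int_G\mu_i\geq c\,e^{-12D_U}$.
\item[(c)] Each label in $\bA_U$ comes from a chart or a neck within distance $D_U+C$ of $U$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $h$ be a triple frame and $y\in Y$. Call $y$ an \emph{anchor of size $r$} if, for some label $A$, the spots of radius at least $r$ contribute at least $cr^2$ to $\mu_A(h',z)$ whenever $\dist(h,h')\leq1$, $\Theta(h')>0$ and $d_h(z,y)\leq cr$.

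There is a large number $H=H(\eta)$ with the following property. If $r\leq1/100$ and no point of $Y$ has distance from $y$ between $r/H$ and $r$, then $y$ is an anchor of size $r/H$. If $y$ is non-special and alone in $B_h(y,r)$, this follows from (Y3). Otherwise the empty annulus defines a gap. Then (Y3) and Lemma~\ref{atlas} show that $\chi_0=1$ for radii comparable to $r/\sqrt H$.

Now let $h$ be a triple frame within distance $R$ of $U$, and let $y$ be one of its three points. Put $r_l=(4H)^{-l}/200$. Suppose that no point of $Y$ within $1/100$ of $y$ is an anchor of size $r_q$. For $l<q$, every such point then has a partner in $Y$ at distance between $4r_{l+1}$ and $r_l$. Starting from $y$ and adding partners at each level produces $2^q$ points which are $r_q$-separated. Each of them, with its last partner and another point of $h$, determines a triple frame at distance $q\log(4H)+O(1)$ from $h$. Boundedly many of these frames lie in any unit ball.

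Fix a base frame $h_0$ for the piece. Seen from $h$, one of the two branches formed at the first level makes a definite angle with the direction of $h_0$. The geodesics from $h_0$ to the $2^{q-1}$ frames in that branch therefore pass at bounded distance from $h$. Consequently, for given $q$, such a frame determines $h$ up to bounded distance. By Lemma~\ref{triples}, the number of charts $U$ for which our supposition holds is at most $C2^{-q}N$.

We can thus move the three points of $h$ by at most $1/100$ to anchors of size $e^{-D_U}$, with $\sum D_U\leq CN$. Let $h_U$ be their frame and $\bA_U$ their labels. Part~(c) holds by construction. By Lemma~\ref{labels}, every spot $(h',z,r)$ with the label of an anchor $y$ has $d_{h'}(z,y)\leq5\eta$, which gives~(a). By (Y3), $\Theta=1$ near $h_U$. Each of the three anchors contributes a factor $ce^{-2D_U}$ to $\mu_i$ on a set of positions of area $ce^{-2D_U}$, which gives~(b).
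\end{proof}

Given a model, a \emph{selection} assigns to each Whitney chart $U$ a triple of labels $\bA_U$ and a frame $h_U$ on its component with $\dist(h_U,U)\leq R+2$. Charts with equal triples must have equal frames. The \emph{selected indices} are the pairs $i=(\bA_U,j)$ for which $h_U(B(z_j,m))$ meets the part of $U$ outside the disks $|x|<2$. We take $m$ so small that these balls avoid the holes and satisfy the hypothesis of Lemma~\ref{anchors}(b). For $\mathbf y=(\mathbf y_i)$, indexed by the selected indices, put
\[
\Lambda\mathbf y=\sum_i\lambda_{h_U}(\mathbf y_i)\in\mathcal F,
\]
evaluated along $v_0$.

\begin{lemma}\label{inverse}
The spaces $W_j$ can be chosen so that, for every model and selection, the operator $(\xi,\mathbf y)\mapsto D\xi-\Lambda\mathbf y$ has a right inverse $\mathsf Q$ with the following properties. If $\mathsf Qf=(\xi,\mathbf y)$, then $\xi$ vanishes at the marked points and
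\[
\|\xi\|\leq C_0\|f\|,\qquad|\mathbf y|\leq C_1\|f\|.
\]
The constant $C_0$ is basic, and $C_1$ is independent of $\eta$, $r_0$ and $\varepsilon$.
\end{lemma}
\begin{proof}
On each Whitney chart $U$, the operator $D$ is a small perturbation of $\dbar$, and it has a right inverse $D_U^{-1}$ of basic norm. On a disk $|x|<5$ it has one with values in decaying functions, because $1/4$ is not a critical weight. We treat a ghost disk and the opposite disk $|x|<5$ as a single chart. There we first solve on the ghost disk, and then add the resulting value at the node to the solution on the other side.

Choose a partition of unity $\kappa_U$ and cutoffs $\kappa_U'$ equal to $1$ on the support of $\kappa_U$. All of these are taken constant on the disks $|x|\leq2$. Put $\xi=\sum\kappa'_UD_U^{-1}(\kappa_Uf)$. Then
\[
D\xi-f=\sum(\dbar\kappa'_U)\,D_U^{-1}(\kappa_Uf).
\]
This error vanishes on the disks $|x|<2$. It is bounded by $C_*\|f\|$ in $C^{2,1/2}$, which is one derivative better than the norm of $\mathcal F$.

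Express the error in terms of the vector fields $V_l$, extend it across the boundary, and cut it into parts supported in the balls $h_U(B(z_j,m/2))$ of the selected indices. These parts have $C^{2,1/2}$ norm at most $C(K,m)\|f\|$, and their supports have bounded overlap. The inclusion of $C^{2,1/2}$ in $C^{1,1/2}$ is a norm limit of operators of finite rank with smooth image. So we can choose $W_j$, depending only on $K$ and $m$, and $\mathbf y$ depending linearly on $f$, such that $\|D\xi-f-\Lambda\mathbf y\|\leq\frac12\|f\|$. A Neumann series completes the proof.
\end{proof}

Choose numbers $0<s_i\leq C$ for the selected indices, and put $\mathbf y_i=s_iw_i$. Let $w'$ denote the remaining variables. Note that $\nu$ is linear in $w$.

\begin{definition}
The \emph{cell} of a model, a selection and the numbers $s_i$ is the set of solutions $(\bx,w)$ with $\bx\in\mathcal B$ and $\|\partial_{\mathbf y}\nu(\bx)-\Lambda\|<1/(4C_1)$.
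\end{definition}

\begin{remark}\label{member}
Consider a solution in $\mathcal B$, with the triples of Lemma~\ref{anchors}. Suppose that the selected frames are within $C_*\eta$ of the frames in that lemma, and that $s_i$ agrees with $\varepsilon\int\mu_i$ within a factor $1+\eta$. Then~\eqref{nu} and Lemma~\ref{anchors}(a) give $\|\partial_{\mathbf y}\nu-\Lambda\|\leq C_2(\eta+r_0)$, with $C_2$ independent of $\eta$ and $r_0$. So the solution lies in the cell.
\end{remark}

Let $\mathsf P=1-\mathsf Q(D,-\Lambda)$ be the projection onto $\mathcal K=\ker(D,-\Lambda)$.

\begin{lemma}\label{graph}
For fixed $w'$, the map $(\mathsf P(\xi,\mathbf y),a,\tau)$ identifies a cell with an open subset of a ball of radius $C$ in $\mathcal K\times\{(a,\tau)\}$. Its inverse is $C$-Lipschitz, and is also Lipschitz in $w'$. Evaluation at any one marked point is a linear map on $\mathcal K$ with a right inverse of norm at most $C$.
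\end{lemma}
\begin{proof}
Use the norm $\max(\|\xi\|/C_0,|\mathbf y|/C_1)$, for which $\|\mathsf Q\|\leq1$. Take two points of the cell with the same $w'$. Let $\Delta$ be the difference of their values of $(\xi,\mathbf y)$, and let $\Delta'$ be the difference of their values of $(a,\tau)$. By (F1), (F2), Lemma~\ref{lipschitz} and the definition of a cell,
\[
\|(D,-\Lambda)\Delta\|\leq\Bigl(C_0\bigl(C_*(\delta_K+r_0)+C\varepsilon\bigr)+\tfrac14\Bigr)\|\Delta\|+C|\Delta'|.
\]
Since $C_0$ is basic, we can arrange that the coefficient of $\|\Delta\|$ is at most $\frac12$. Then $\|\Delta\|\leq2\|\mathsf P\Delta\|+C|\Delta'|$.

The same estimate shows that, near a point of the cell and for nearby values of $(\mathsf P(\xi,\mathbf y),a,\tau,w')$, the equation is a fixed point problem for a contraction on the image of $\mathsf Q$. This gives openness and the dependence on $w'$. Finally, $\mathsf P$ does not change values at marked points. Applying it to sections supported near one marked point gives the required right inverse.
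\end{proof}

\section{The exponential bound}\label{bound}
From now on, constants may depend on $\varepsilon$.

\subsection{Counting cells}
A point of a cell includes an identification of each component with the standard sphere or disk. We call this a \emph{presentation} of the solution. The groups $G_v=G$ or $PSL_2(\R)$ act on presentations, where we omit the ghost disk since it has already been normalized.

To account for this action, designate three directions of each component, in some order. Represent a direction which is a neck by passing to the next component in the doubled tree, taking its first designated direction that does not lead back, and continuing until a marked point or a non-special point of $Y$ is reached. The positions on $\Sigma_v$ of the three representatives determine a frame $h_v$, which is equivariant under $G_v$ and unchanged by the other groups. Choose $\overline h_v$ with $h_v\overline h_v^{-1}$ close to the identity, and let $\Gamma_v$ be the component of $\log(h_v\overline h_v^{-1})$ in the Lie algebra of $G_v$. We call these choices \emph{gauge data}, and write $\Gamma=(\Gamma_v)$. As $g_v$ ranges over a fixed small neighborhood $O_v$ of the identity, $\Gamma_v$ covers a ball of fixed radius.

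Let $N_v$ be the number of charts of $\Sigma_v$. We only use presentations in which some chart of each component is at bounded distance from the identity. All of its charts are then within distance $CN_v$ of the identity, so its directions are $C^{-N_v}$-separated. The representatives move with bounded speed, as in the proof of Lemma~\ref{lipschitz}. Therefore $\Gamma_v$ is $C^{N_v}$-Lipschitz, and $\overline h_v$ can be taken from a list of $C^{N_v}$ frames.

\begin{lemma}\label{count}
For each $N$ and $\ell$ there is a list of at most $\ell!\,C^N$ cells with gauge data, having the following property. Every solution with $\ell$ interior marked points and $\sum\#Y\leq N$ has a presentation and gauge data whose translates by $\prod O_v$ all lie in cells from the list, with $\|\xi\|,|a|\leq r_0/2$. The cells on the list satisfy $\prod_is_i^{-1}\leq C^N$.
\end{lemma}
\begin{proof}
We show that each part of the data can be chosen in at most $C^N$ ways.

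\emph{The atlases.} Fix a uniformly discrete subset of $G$ which is very dense compared with $r_0$, and whose real elements are equally dense in $PSL_2(\R)$. Move each chart and hole coordinate into this set. This changes the parameters $a$ by less than $r_0/2$. Join two points of the set if their distance is at most a suitable constant. This gives a graph of bounded degree, in which an atlas is a connected set of at most $N_v$ vertices passing near the identity. There are at most $C^{N_v}$ such sets.

\emph{The tree.} The pattern in which the holes are joined is a planar tree with $O(N)$ edges. Numbering the boundary marked points costs a factor of at most $N$, and numbering the interior ones costs the factor $\ell!$.

\emph{The base map.} The coordinates on $M$ for each neck can be taken from a fixed finite list. The map on the components is bounded in $C^4$ on each Whitney chart, and it decays at rate $3/4$ on each hole. By the Arzel\`a--Ascoli theorem, $C$ choices for each chart determine it within $r_0/2$ in the norm of $\mathcal E$. For each combination of choices that occurs, we take one such map as $v_0$.

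\emph{The selection.} There are at most $C^N$ families of positive integers $D_U$ with sum at most $CN$. Given $D_U$, there are at most $C^{D_U}$ possibilities for $\bA_U$. Indeed, by Lemma~\ref{anchors}(c), each label is reached from $U$ along a geodesic of length at most $D_U+C$. This geodesic crosses $O(D_U)$ necks, and a segment of length $l$ within one component can end at no more than $Ce^{2l}$ of its charts. There are $C$ choices for $h_U$ within $\eta$. By Lemma~\ref{anchors}(b), there are $CD_U$ choices for each of the boundedly many numbers $s_i$ belonging to $U$, within a factor $1+\eta$. These numbers satisfy $s_i\geq ce^{-12D_U}$.

\emph{The gauge data.} There are at most $(CN_v)^3C^{N_v}$ choices for each component.

Remark~\ref{member} shows that the resulting cells contain the required presentations.
\end{proof}

\subsection{The operations}
Let $Z_{k+1,\ell}(\beta)$ be the space of isomorphism classes of solutions of class $\beta$ with $k+1$ boundary and $\ell$ interior marked points, with the Gromov topology. Its subset where all $|w_i|\leq1$ is compact. Indeed, by Lemmas~\ref{energy} and~\ref{count} a subsequence of any sequence lies in one cell. Its data subconverge in $\mathcal B$, and the limit is a solution by Lemma~\ref{lipschitz}. The same argument shows that only finitely many classes of bounded area occur for given $k$ and $\ell$.

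Conversely, solutions converging to a given one eventually have no peaks in its necks, so by Lemma~\ref{decay} their data converge in its cell. Thus $Z_{k+1,\ell}(\beta)$ is locally the quotient of a cell by the local action of $\prod G_v$, after forgetting the variables that do not enter the equation. The stabilizers are finite.

By Lemma~\ref{graph}, a cell is a Lipschitz manifold with corners, on which the evaluation map $\mathrm{ev}_0$ is a coordinate projection. The transition maps between cells are locally Lipschitz. This is clear for $a$, $\tau$ and the map on the Whitney charts, and these determine the functions $\xi_\pm$ in a Lipschitz manner through~\eqref{split}. The relative spin structure orients the determinant line of $D$, and hence the cells, as in~\cite[Chapter 8]{FOOO}. The spaces $W_j$ have even dimension, so they introduce no signs.

Let $\varpi$ be the product of the forms $\varpi_j(w_i)$ over all indices $i=(\bA,j)$. With the signs of~\cite{ST22}, define
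\begin{equation}\label{defq}
\q^\beta_{k,\ell}(\alpha_1,\ldots,\alpha_k;\gamma_1,\ldots,\gamma_\ell)=\pm(\mathrm{ev}_0)_*\Bigl(\bigwedge_j\mathrm{evi}_j^*\gamma_j\wedge\bigwedge_j\mathrm{ev}_j^*\alpha_j\wedge\varpi\Bigr).
\end{equation}
To compute the pushforward, use a Lipschitz partition of unity. On a cell, multiply by the pullback under $\Gamma$ of a bump form of integral $1$, integrate over the fiber, and divide by the order of the stabilizer. Variables that do not enter the equation integrate to $1$, so the result does not depend on the cell. We set $\q^0_{1,0}=d$. We define $\q_{-1,\ell}^\beta$ by integrating over $Z_{0,\ell}(\beta)$, and operations $\q_{\emptyset,\ell}$ with values in $\mathcal A(M)$ by using solutions without boundary.

Flat forms can be pulled back by Lipschitz maps~\cite{Whi57}. Stokes' theorem and base change for coordinate projections hold for them by smooth approximation. The boundary faces of a cell are the loci where $t=0$ at a boundary neck or at a ghost disk. Since $\nu$ is defined one piece at a time, a face of the first kind is a fiber product over $L$ of two spaces of solutions, carrying the product of their forms $\varpi$. A face of the second kind is the fiber product of $L$ with a space of closed solutions. These are the only geometric inputs to the proof of the structure equations in~\cite[Section 2]{ST22}, so those equations hold for~\eqref{defq}. They show in particular that the outputs are again flat. Cyclic symmetry holds because $\nu$ does not depend on the numbering of the marked points.

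\begin{proof}[Proof of Theorem~\ref{main}]
By the isoperimetric inequality for the pair $(M,L)$~\cite[4.4.2]{Fed69}, the energy of a map in a nonzero class is bounded below. Hence (i) follows from Lemma~\ref{energy}.

For (ii), Lemma~\ref{energy} lets us apply Lemma~\ref{count} with $N=C(A+k+\ell+2)$. Take inputs of norm at most $1$, which we may assume to be smooth. The translates of a presentation sweep out a set of values of $\Gamma$ of volume at least $c^N$. By Fubini's theorem, it suffices to bound by $C^N$ the absolute fiber integral over one cell of the integrand of~\eqref{defq} multiplied by the volume form $d\Gamma$. We may fix $w'$, since its distribution is a probability measure.

In coordinates, this form is a sum of at most $C^N$ terms
\[
f\,df_1\wedge\cdots\wedge df_e,\qquad e\leq CN.
\]
Here each $f_l$ is a coordinate of an evaluation map, of some $\mathbf y_i$, or of $C^{-N_v}\Gamma_v$. By Lemma~\ref{graph}, these functions are $C$-Lipschitz on the domain of the graph. The substitution $w_i=\mathbf y_i/s_i$ contributes a bounded power of $\prod s_i^{-1}$ to $f$. Hence $|f|\leq C^N$.

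A fiber of $\mathrm{ev}_0$ is a subset of a ball $B$ of radius $C$ in a normed space. Its dimension $e'$ must satisfy $e-n\leq e'\leq e$ for the pushforward to be nonzero. Expanding in the base directions leaves at most $(Ce)^n$ Jacobian determinants of $e'$ of the functions $f_l$ along the fiber. At almost every point, the derivative of such a map sends $B$ into a cube of side $2C^2$. So its determinant is at most $(2C^2)^{e'}/\mathrm{vol}(B)$, and the integral of the absolute value of the determinant is at most $(2C^2)^{e'}\leq C^N$. This proves (ii). The same argument gives (i) and (ii) for $\q_{\emptyset,\ell}$, with $k=0$.

Any two sets of choices, including $J$, are joined by a Lipschitz path of choices, as explained in Appendix~\ref{choices}. The equation depends on the path parameter in a Lipschitz manner, so this parameter can be treated like $a$ in Lemma~\ref{graph}. The parametrized spaces then define operations $\widetilde\q$ on flat forms on $[0,1]\times L$. These restrict to the given operations at the two ends and satisfy the structure equations of~\cite[Section 4]{ST22}, so they form a pseudo-isotopy. They also satisfy~(i), with $\hbar$ depending on the path of almost complex structures and metrics. The last assertion of the theorem is proved in Section~\ref{comparison}.
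\end{proof}

\begin{remark}\label{holonomy}
The norm of $\beta$ in $H_2(M,L;\R)$ is at most $CE$. Hence the holonomy of a fixed $GL(1,\C)$ local system along $\partial\beta$ is at most $C^N$. Theorem~\ref{main} therefore remains true when the operations are weighted by holonomy.
\end{remark}

\section{The open Gromov--Witten potential}\label{theogw}
\subsection{Convergence}
We use series in monomials $T^\beta$, of valuation $\omega(\beta)$, and in finitely many formal variables, each of valuation $3\kappa$. For $b$ of odd degree and closed $\gamma$ of even degree, both of valuation greater than $2\kappa$, put
\[
\m^\gamma(e^b)=\sum_{\beta,k,\ell}\frac{T^\beta}{\ell!}\q^\beta_{k,\ell}(b^{\otimes k};\gamma^{\otimes\ell})=db+\q^0_{0,1}(\gamma)+\mathcal R(b,\gamma).
\]
Define $\m^\gamma_k$, $\m_{-1}^\gamma$ and $\q_\emptyset^\gamma$ by the analogous sums, and define $\Psi(b,\gamma)$ by~\eqref{potential}.

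Shift the valuations of all inputs and of the output by $2\kappa$. By Theorem~\ref{main}(i), every operation in $\mathcal R$ then has positive valuation, and only finitely many have valuation below a given bound. So we have a gapped filtered $A_\infty$-algebra deforming $(\mathcal A(L),d)$, to which the homological algebra of~\cite[Chapters 4 and 5]{FOOO} applies. We need two consequences. First, the Hodge homotopy $\mathsf H=d^*\Delta^{-1}$ gives a canonical model on harmonic forms, which is cyclic~\cite[Section 10]{F10}. Every solution of $\m^\gamma(e^b)=0$ is gauge-equivalent to one of the form $b(x,\gamma)$, where $x$ is harmonic and $b(x,\gamma)$ is determined by
\begin{equation}\label{fixed}
b=x-\mathsf H\bigl(\q^0_{0,1}(\gamma)+\mathcal R(b,\gamma)\bigr).
\end{equation}
Second, a Maurer--Cartan element at one end of a pseudo-isotopy extends over $[0,1]\times L$, uniquely up to gauge equivalence.

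\begin{proof}[Proof of Theorem~\ref{convergence}]
Let $T$ be a small positive real number. Replace each operation in $\mathcal R$ by its norm and $T^\beta$ by $T^{\omega(\beta)}$, and evaluate the resulting series at $\|b\|=\|\gamma\|=T^{2\kappa}$. By Theorem~\ref{main}, its value is at most
\[
\sum_{k+\ell\geq2}(CT^{2\kappa})^{k+\ell}+CT^{\hbar-\kappa}\sum_{k,\ell,j\geq0}(CT^\kappa)^{k+\ell}(CT)^j=O(T^{4\kappa}).
\]
The operator $\mathsf H$ and the harmonic projection are bounded on $L^\infty$. By Cauchy's estimate, the scalar majorant of~\eqref{fixed} is therefore a contraction on $\|b\|\leq T^{2\kappa}/2$, provided that $\|x\|,\|\gamma\|\leq cT^{2\kappa}$. Its solution is a sum over trees of products of norms, and it majorizes the sums over trees that define the canonical model. At $\|x\|=\|\gamma\|=T^{3\kappa}$, the resulting majorant of the canonical operations is $O(T^{3\kappa})$, and so is at most $1$. This is the stated inequality.

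The $A_\infty$ relations hold for real $T$ because absolutely convergent series can be rearranged. The same computation shows that $\Psi$ converges for $\|b\|,\|\gamma\|\leq T^{2\kappa}$, and that it differs from its quadratic terms of class $0$ by $O(T^{6\kappa})$. Hence the canonical potential $\Psi(b(x,\gamma),\gamma)$ converges too.
\end{proof}

\subsection{Wall-crossing}
Let $\widetilde b$ be any odd element on a pseudo-isotopy, with restrictions $b_0$ and $b_1$ to the ends. Summing the cyclic form of the structure equations~\cite[Section 4]{ST22} over all numbers of inputs gives
\begin{equation}\label{wall}
\Psi_1(b_1,\gamma)-\Psi_0(b_0,\gamma)=\pm\frac12\int_{[0,1]\times L}\widetilde\m^\gamma(e^{\widetilde b})\wedge\widetilde\m^\gamma(e^{\widetilde b})\pm\int_{[0,1]\times L}\widetilde\q^{\,\gamma}_\emptyset .
\end{equation}
This is the computation behind the invariance theorems of~\cite{F11,ST21}, and it does not use a unit. For a Maurer--Cartan element only the count of spheres remains. For a constant path of choices that count vanishes, so $\Psi$ is gauge-invariant.

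\begin{proof}[Proof of Corollary~\ref{cy}]
By Remark~\ref{holonomy} we may include the local system. Choose an integer $D$ such that $\kappa$ and all periods of $\omega$ lie in $\frac1D\mathbb Z$, and put $q=T^{1/D}$. For $x\in H^1(L;\C)$, let $\psi(q,x)=\Psi(b(T^{3\kappa}x,0))$. By Theorem~\ref{convergence}, $\psi$ lies in the ring $\C\{q,x\}$ of convergent power series. By gauge invariance, $\Psi(b)=\psi(q,x_0)$ for some $x_0$ of positive valuation. Cyclic symmetry and the Maurer--Cartan equation give $\partial_x\psi(q,x_0)=0$.

Let $\mathfrak p\subset\C\{q,x\}$ be the kernel of evaluation at $(q,x_0)$. It is a prime ideal which contains $\partial_x\psi$ and does not contain $q$. Extend $q$ to a system of parameters $(q,z)$ of $\C\{q,x\}/\mathfrak p$, so that this domain is finite over $\C\{q,z\}$. The monic minimal polynomial $F(q,z,Z)$ of $\psi$ has coefficients in $\C\{q,z\}$.

On the smooth part of the zero set of $\mathfrak p$, the form $d\psi$ is a multiple of $dq$. Differentiating $F(q,z,\psi)=0$ therefore gives $(\partial_{z_j}F)(q,z,\psi)=0$. This polynomial has smaller degree in $Z$, so it vanishes identically. Hence $F\in\C\{q\}[Z]$. The series $\Psi(b)$ is a root of $F$, and all roots of $F$ are convergent Puiseux series.
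\end{proof}

\subsection{Homology spheres}\label{spheres}
Let $L$ be as in Corollary~\ref{growth}, and let $X$ be a smooth real chain bounding it. Put $\gamma=t_0\cdot1+\sum t_j\gamma_j$, and define
\[
\Phi(b,\gamma)=\Psi(b,\gamma)\pm\int_X\bigl(\q_\emptyset^\gamma-\tfrac12\gamma\wedge\gamma\bigr).
\]
This is the correction used in~\cite{ST23}. The form $\widetilde\q_\emptyset^{\,\gamma}$ is closed, so by Stokes' theorem on $[0,1]\times X$ we can choose the sign to cancel the last term of~\eqref{wall}. The remaining term is quadratic in $\widetilde\m^\gamma(e^{\widetilde b})$. Therefore both $\Phi$ and $\partial_{t_0}\Phi$, the latter taken at fixed $b$, are invariant on Maurer--Cartan elements.

We let the bulk variable $t_0$ stand in for the multiple of the unit in the weak Maurer--Cartan equation. Given formal variables $s,t_1,\ldots,t_m$, consider the following equations for $b$ and $t_0$:
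\begin{equation}\label{pointlike}
\m^\gamma(e^b)=0,\qquad\partial_{t_0}\Phi(b,\gamma)=s.
\end{equation}

\begin{lemma}\label{omega}
The equations~\eqref{pointlike} have a unique solution up to gauge equivalence. The series $\Omega(s,t_1,\ldots,t_m)=\Phi(b,\gamma)-t_0s$ is independent of $J$ and of the perturbation. For small real $T$, it converges absolutely when $|s|,|t_j|\leq T^{3\kappa}$.
\end{lemma}
\begin{proof}
We may take $b=b(x,\gamma)$, where $x$ is the harmonic $n$-form with integral $\sigma$. The Maurer--Cartan equation then reduces to its harmonic part, which lies in $H^{\mathrm{even}}(L)=H^0(L)$.

The operation $\q^0_{0,1}$ induces restriction on cohomology, up to sign. Indeed, by Theorem~\ref{main}(i) its moduli space has no boundary, and as $\varepsilon\to0$ it is cobordant to the space of constant maps. In particular, $\q^0_{0,1}(1)=\pm1$. So~\eqref{pointlike} takes the form
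\[
t_0=f_1(\sigma,t_0,t),\qquad\pm\sigma+f_0(t_0,t)+f_2(\sigma,t_0,t)=s,
\]
where $t=(t_1,\ldots,t_m)$ and $f_0$ is linear. By the proof of Theorem~\ref{convergence}, the majorants of $f_1$ and $f_2$ are $O(T^{4\kappa})$ on a polydisk of radius $cT^{2\kappa}$.

Iteration gives a unique formal solution $(\sigma,t_0)$. The iteration is also a contraction in the Banach algebra of series that converge absolutely for $|s|,|t_j|\leq T^{3\kappa}$. So the solution converges there, and so does $\Omega$. Finally, a solution extends across any pseudo-isotopy with the same $t_0$, and at the other end it has the same values of $\Phi$ and $\partial_{t_0}\Phi$.
\end{proof}

Following~\cite{ST21}, we define $\OGW_{\beta,k}(\gamma_{j_1},\ldots,\gamma_{j_\ell})$ to be the coefficient of $T^\beta$ in $\partial_s^k\partial_{t_{j_1}}\cdots\partial_{t_{j_\ell}}\Omega$ at the origin.

\begin{proof}[Proof of Corollary~\ref{growth}]
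Fix a small $T$. By Lemma~\ref{omega}, the coefficient of $T^\beta s^kt_{j_1}\cdots t_{j_\ell}$ in $\Omega$ is at most $CT^{-\omega(\beta)-3\kappa(k+\ell)}$. Differentiation contributes a factor of at most $k!\,\ell!$.
\end{proof}

\section{Comparison with the regular case}\label{comparison}
The compactness argument of Section~\ref{bound} is uniform in $\varepsilon$, since the models do not depend on it. Hence, as $\varepsilon\to0$, solutions of a fixed type subconverge to $J$-holomorphic stable maps. In this sense our spaces always regularize the usual moduli spaces. When the latter are already regular, we can pass to the limit.

\begin{theorem}
Suppose, as in~\cite{ST21,ST22}, that all genus zero $J$-holomorphic stable maps with at most one boundary component are regular, and that evaluation at the output marked point is a submersion. Then our operations are pseudo-isotopic to those of~\cite{ST22}. If $L$ is as in Corollary~\ref{growth}, our invariants $\OGW_{\beta,k}$ agree up to sign with those of~\cite{ST21} whenever $k>0$ or $\beta$ is not in the image of $H_2(M;\mathbb Z)$.
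\end{theorem}
\begin{proof}
Consider the path of equations in which the amplitude runs from $0$ to $\varepsilon$. At positive amplitude we have the charts of Lemma~\ref{graph}. Near a $J$-holomorphic curve, we cut only at its nodes and marked points. By regularity, the linearized operator is surjective without the variables $\mathbf y$. By Lemma~\ref{lipschitz}, the Lipschitz constant of $\nu$ tends to $0$ with the amplitude. So the contraction argument in Lemma~\ref{graph} gives a chart near this curve, in which the amplitude and all of the variables $w$ are free parameters. The submersion hypothesis lets us take evaluation at the output as another coordinate.

The parametrized spaces therefore define a pseudo-isotopy. At amplitude $0$ the form $\varpi$ integrates to $1$, and~\eqref{defq} is the definition in~\cite{ST22}, extended from smooth forms to flat forms.

At amplitude $0$, the fundamental class axiom~\cite[Theorem 3]{ST22} shows that $t_0$ enters $\m^\gamma(e^b)$ only through the term $-t_0\cdot1$. It enters $\Phi$ only through $\pm t_0\int_Lb$. So~\eqref{pointlike} says that $b$ is a weak bounding cochain for $\sum_{j\geq1}t_j\gamma_j$ with $\int_Lb=\pm s$. This is the point-like bounding chain of~\cite{ST21}. Up to sign, $\Omega$ is its potential plus an integral over $X$. That integral is independent of $s$ and involves only classes coming from $H_2(M;\mathbb Z)$.
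\end{proof}

\appendix
\section{The order of choices}\label{choices}
Each item below is chosen after the ones above it. No item depends on the class or the number of marked points of a curve.
\begin{itemize}
\item The gradient threshold $\theta$ is small enough for Lemma~\ref{decay} and for the local right inverses in Lemma~\ref{inverse}.
\item The set $\mathcal P$ is large enough to provide three zeros in every core.
\item The threshold $\theta_1$ is small enough for (Y3), and for each non-special point of $Y$ to carry energy $4\theta_1^2$. This fixes the basic constants, including $C_0$.
\item The length $K$ is so large that $C_*\delta_K$ is much less than $\theta_1$ and $1/C_0$. This fixes $R$.
\item The radius $m$ is much less than $e^{-R}$, and the spaces $W_j$ are then chosen as in Lemma~\ref{inverse}. This fixes $C_1$ and $C_2$.
\item The number $\eta$ is small enough for Lemma~\ref{labels}, and is much less than $m$ and $1/(C_1C_2)$.
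\item The radius $r_0$ is small enough for Lemma~\ref{labels}, Remark~\ref{member} and Lemma~\ref{graph}.
\item The amplitude $\varepsilon$ is small enough to absorb every term $C\varepsilon$ in Sections~\ref{thickthin} and~\ref{charts}, and to give the prescribed $\kappa$ in Lemma~\ref{energy}.
\end{itemize}
The numbers $K$ and $r_0$ are used only in the analysis and do not enter $\nu$.

Each requirement can be met uniformly when the earlier data, including $J$ and the metric, vary in a compact family. The proofs also allow us to add further maps $\pi$ and further spaces $W_j$, the latter with their own radii, vector fields and forms $\varpi_j$. Their contributions may be multiplied by arbitrary factors in $[0,1]$, since only upper bounds are needed for them.

It follows that any two sets of choices can be joined by a Lipschitz path. We move one item at a time. Before moving it, we refine the later items, starting with $\varepsilon$, until they are adequate for the whole move. Numbers, metrics and almost complex structures are moved continuously. A finite family is changed by switching on the new members and then switching off the old ones.

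\begin{thebibliography}{FOOO20}
\bibitem[Arn90]{Arn90} V.~I. Arnold, \emph{Dynamics of complexity of intersections}, Bol. Soc. Brasil. Mat. 21 (1990).
\bibitem[CLLT17]{CLLT17} K.~Chan, S.-C. Lau, N.~C. Leung and H.-H. Tseng, \emph{Open Gromov--Witten invariants, mirror maps, and Seidel representations for toric manifolds}, Duke Math. J. 166 (2017).
\bibitem[CM07]{CM07} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. 5 (2007).
\bibitem[CI15]{CI15} T.~Coates and H.~Iritani, \emph{On the convergence of Gromov--Witten potentials and Givental's formula}, Michigan Math. J. 64 (2015).
\bibitem[DK90]{DK90} S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.
\bibitem[Fed69]{Fed69} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem[F10]{F10} K.~Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).
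\bibitem[F11]{F11} K.~Fukaya, \emph{Counting pseudo-holomorphic discs in Calabi--Yau 3-fold}, Tohoku Math. J. 63 (2011).
\bibitem[FOOO]{FOOO} K.~Fukaya, Y.-G. Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
\bibitem[FOOO20]{FOOO20} K.~Fukaya, Y.-G. Oh, H.~Ohta and K.~Ono, \emph{Kuranishi structures and virtual fundamental chains}, Springer, 2020.
\bibitem[FO99]{FO99} K.~Fukaya and K.~Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).
\bibitem[Gro13]{Gro13} Y.~Groman, \emph{A thick-thin decomposition of $J$-holomorphic curves}, arXiv:1311.7564.
\bibitem[GS14]{GS14} Y.~Groman and J.~P. Solomon, \emph{A reverse isoperimetric inequality for $J$-holomorphic curves}, Geom. Funct. Anal. 24 (2014).
\bibitem[GS16]{GS16} Y.~Groman and J.~P. Solomon, \emph{$J$-holomorphic curves with boundary in bounded geometry}, J. Symplectic Geom. 14 (2016).
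\bibitem[Han24]{Han24} S.~Haney, \emph{Infinity inner products and open Gromov--Witten invariants}, arXiv:2406.08693.
\bibitem[HH26]{HH26} A.~Hirschi and K.~Hugtenburg, \emph{Open Gromov--Witten invariants in genus zero and Lagrangian cobordisms}, arXiv:2605.27122.
\bibitem[HWZ17]{HWZ17} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Applications of polyfold theory I: the polyfolds of Gromov--Witten theory}, Mem. Amer. Math. Soc. 248 (2017).
\bibitem[Iri26]{Iri26} H.~Iritani, \emph{Convergence of Gromov--Witten potentials by localization}, arXiv:2611.41362.
\bibitem[Kon95]{Kon95} M.~Kontsevich, \emph{Homological algebra of mirror symmetry}, Proceedings of the ICM (Z\"urich, 1994), Birkh\"auser, 1995.
\bibitem[MW09]{MW09} D.~R. Morrison and J.~Walcher, \emph{D-branes and normal functions}, Adv. Theor. Math. Phys. 13 (2009).
\bibitem[PSW08]{PSW08} R.~Pandharipande, J.~Solomon and J.~Walcher, \emph{Disk enumeration on the quintic 3-fold}, J. Amer. Math. Soc. 21 (2008).
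\bibitem[ST21]{ST21} J.~P. Solomon and S.~B. Tukachinsky, \emph{Point-like bounding chains in open Gromov--Witten theory}, Geom. Funct. Anal. 31 (2021).
\bibitem[ST22]{ST22} J.~P. Solomon and S.~B. Tukachinsky, \emph{Differential forms, Fukaya $A_\infty$ algebras, and Gromov--Witten axioms}, J. Symplectic Geom. 20 (2022).
\bibitem[ST23]{ST23} J.~P. Solomon and S.~B. Tukachinsky, \emph{Relative quantum cohomology}, arXiv:1906.04795.
\bibitem[W12]{W12} J.~Walcher, \emph{On the arithmetic of D-brane superpotentials. Lines and conics on the mirror quintic}, Commun. Number Theory Phys. 6 (2012).
\bibitem[Whi57]{Whi57} H.~Whitney, \emph{Geometric integration theory}, Princeton University Press, 1957.
\end{thebibliography}
\end{document}
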